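\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}
\title[Isometries of spaces of Lagrangian submanifolds]{Isometries of Hofer's metric on spaces of Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every surjective isometry between Hamiltonian isotopy classes of closed Lagrangian submanifolds, equipped with Hofer's metric, is induced by a bijection of the ambient manifolds which is symplectic or antisymplectic on a dense open set. On surfaces this bijection is a homeomorphism. In every higher dimension it can be discontinuous.
\end{abstract}
\maketitle

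\section{Introduction and Statements of the Results}

A symplectic manifold $(M,\omega)$ gives rise to several infinite dimensional metric spaces. The best known is the group $\Ham(M)$ of compactly supported Hamiltonian diffeomorphisms with the metric of Hofer \cite{Ho}. Next to it stand the \emph{orbits}
\[
\LL=\{h(L_0)\,:\,h\in\Ham(M)\}
\]
of Lagrangian submanifolds $L_0$. In this paper symplectic manifolds are connected, of positive dimension and without boundary, and Lagrangian submanifolds are smooth, embedded, closed and connected. For a compactly supported Hamiltonian $H$ with flow $\phi_H^t$ put $\|H\|=\int_0^1\osc H_t\,\dd t$, where $\osc=\max-\min$. Hofer's distance on $\LL$ is
\[
d_H(A,B)=\inf\{\|H\|\,:\,\phi_H^1(A)=B\}.
\]
By a theorem of Chekanov \cite{Ch}, this is a metric if $M$ is closed or convex at infinity.

It is a basic problem about any metric space to find its isometries. In the present case the problem asks whether the symplectic manifold can be recovered from the energies needed to move one Lagrangian to another. The study of isometries in Hofer's geometry goes back to Lalonde and Polterovich \cite{LP}, who investigated those isometries of $\Ham(M)$ which come from symplectomorphisms. Han \cite{Han} did the same for the spectral metric. For orbits of Lagrangians one has descriptions of the smooth geodesics, due to Milinkovi\'c \cite{Mi} and to Iriyeh and Otofuji \cite{IO}. As far as we know, however, it has not been decided for any orbit, even one of circles in the plane, whether an isometry must come from a transformation of $M$. Our aim is to decide this, and to find out whether such a transformation must be a symplectomorphism up to sign. The first answer is positive and the second is negative.

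The problem has a linear model. The tangent space of $\LL$ at $L$ is $C^\infty(L)/\R$ with the norm $\osc$. Gy\H ory and Moln\'ar \cite{GM} showed that the linear bijections of $C(X)$ which preserve the diameter of the range are, modulo constants, unimodular multiples of composition operators; see also \cite{Ca, GU}. This theorem cannot simply be applied to the derivative of an isometry. Lagrangians which are close in Hofer's metric need not be close as submanifolds, and we shall see that isometries need not even be continuous in the smooth topology.

Only two properties of Hofer's metric will matter, and we formulate them now. A \emph{chart} at $L\in\LL$ is a symplectic identification of a disc bundle $D_R^*L=\{|\xi|<R\}\subset T^*L$ with a neighbourhood of $L$ in $M$, equal to the identity on $L$. A function $f\in C^\infty(L)$ is \emph{admissible} if $|\dd f|<R$. The graph of $\dd f$ is then an element $L_f$ of $\LL$, and we say that it \emph{lies in the chart}. The charts define the \emph{smooth topology} of $\LL$, in which a basic neighbourhood of $L$ consists of the $L_f$ with $f$ small in $C^\infty(L)$. Given a metric $d$ on $\LL$, we call a chart \emph{flat} if
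\[
d(L_f,L_g)=\osc(f-g)
\]
for all admissible $f,g$. We call $d$ a \emph{flat metric} if it is invariant under $\Ham(M)$ and there is a flat chart at some, hence at every, element of $\LL$.

On the orbit of the zero section of a cotangent bundle, both Viterbo's spectral metric and Hofer's metric are flat \cite{Vi, Mi}. In Lemma~\ref{L:hofer} we check that Hofer's metric is flat on every orbit in a manifold which is closed or convex at infinity. The theorems below therefore apply in all these cases. The first one is our main result.

\begin{theorem}\label{T:main}
Let $\LL$ and $\LL'$ be orbits in $(M,\omega)$ and $(M',\omega')$, equipped with flat metrics, and let $\Phi:\LL\to\LL'$ be a surjective isometry. Then there is a unique bijection $\psi:M\to M'$ such that
\[
\Phi(L)=\psi(L)\qquad(L\in\LL).
\]
It maps every $L\in\LL$ homeomorphically onto $\Phi(L)$. Moreover, there is a sign $\sigma\in\{1,-1\}$ such that, for every integer $k\geq1$, the map $\psi$ restricts to a $C^k$-diffeomorphism between dense open subsets of $M$ and $M'$ which satisfies $\psi^*\omega'=\sigma\omega$.
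\end{theorem}

In particular, the abstract metric space $\LL$ determines the dimension of $M$ and the homeomorphism type of $L_0$. It also determines the homeomorphism type of $A\cap B$ for any two of its points $A,B$. Thus it knows which Lagrangians are disjoint, and whether $L_0$ is displaceable.

In two situations $\psi$ is regular everywhere.

\begin{theorem}\label{T:regular}
Let $\Phi$ and $\psi$ be as in Theorem~\ref{T:main}.
\begin{enumerate}
\item[(i)] If $\dim M=2$, then $\psi$ is a homeomorphism.
\item[(ii)] The map $\psi$ is a smooth symplectic or antisymplectic diffeomorphism if and only if $\Phi$ is a homeomorphism for the smooth topologies.
\end{enumerate}
\end{theorem}

One might expect the exceptional set in Theorem~\ref{T:main} to be always empty. Our last result shows that this fails for every orbit, and that part (i) of Theorem~\ref{T:regular} holds in no other dimension.

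\begin{theorem}\label{T:exotic}
Let $\LL$ be an orbit in $M$, equipped with a $\Ham(M)$-invariant metric.
\begin{enumerate}
\item[(i)] Some surjective isometry of $\LL$ is induced by a homeomorphism of $M$ which is not locally Lipschitz.
\item[(ii)] If $\dim M\geq4$, then some surjective isometry of $\LL$ is induced by a discontinuous bijection of $M$.
\end{enumerate}
\end{theorem}

Non-smooth homeomorphisms of surfaces which preserve the class of smooth curves were found earlier by Le Roux and Wolff \cite{LW}; see also \cite{Bo}.

\section{Proofs}

We write $\dim M=2n$. Our conventions are $\omega(X_H,\cdot)=\dd H$, and $\omega=\dd\xi\wedge\dd x$ on cotangent bundles. The letters $C,c$ denote positive constants which may change from line to line.

The first lemma serves only to show that the theorems apply to Hofer's metric. Its proof rests on an inequality of the type introduced by Barraud and Cornea \cite{BC}; see also \cite{Cha}.

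\begin{lemma}\label{L:hofer}
If $M$ is closed or convex at infinity, then $d_H$ is a flat metric on every orbit in $M$.
\end{lemma}

\begin{proof}
Invariance is clear. Fix a chart $D_R^*L$. Cut-off fibrewise translations show that $d_H(L_f,L_g)\leq\osc(f-g)$, and that $d_H(L_f,L_g)=d_H(L,L_{f-g})$ if $\dd f$ and $\dd g$ are small. So we have to prove $d_H(L,L_f)\geq\osc f$ for small $\dd f$.

Fix a compatible almost complex structure $J_0$, of contact type at infinity if $M$ is not closed. Let $J$ be any compatible structure equal to $J_0$ outside $D^*_{R/2}L$. By exactness, a nonconstant $J$-holomorphic sphere, or disc with boundary on $L$, must leave $D_R^*L$. By monotonicity its area is at least some $\hbar>0$ which does not depend on $J$.

We use the following standard consequence of Gromov's continuation argument \cite{Gr}; see \cite{Oh1}, and \cite{Oh2} for the point constraint. If $\|H\|<\hbar$, $z\in L$ and $k>0$, then there is a smooth map $u:\R\times[0,1]\to M$ with boundary on $L$ such that $u(0,0)=z$ and
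\begin{equation}\label{E:floer}
\partial_su+J\bigl(\partial_tu-\beta(s)X_{H_t}(u)\bigr)=0,\qquad
\iint|\partial_su|^2\leq\|H\|.
\end{equation}
Here $\beta$ is a compactly supported cut-off function equal to $1$ on $[-k,k]$.

{\sc Step 1.} Suppose that a closed ball $B\subset\mathbb C^n$ of radius $r$, centred at $0$, is symplectically embedded in $D^*_{R/2}L$, meets $L$ exactly in $B\cap\R^n$, and is disjoint from $A\in\LL$. We claim that
\[
d_H(A,L)\geq\min\{\hbar,\pi r^2/2\}.
\]
Choose $J$ standard on $B$, and let $z$ be the centre of $B$. Let $\phi_H^1(A)=L$ and $\|H\|<\hbar$. Reparametrize time to obtain Hamiltonians $H^k$ with the same norm and time-one map which vanish for $t\leq1-1/k$. Let $u_k$ solve \eqref{E:floer} for $H^k$ and $k$. By the maximum principle all $u_k$ stay in one compact set.

For $|s|\leq k$ the path $t\mapsto(\phi^t_{H^k})^{-1}(u_k(s,t))$ ends on $A$, and its speed is at most $C|\partial_su_k|$ with $C$ independent of $k$. Hence
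\[
\dist(u_k(s,t),A)\leq C\int_t^1|\partial_su_k(s,\tau)|\,\dd\tau
\qquad(|s|\leq k,\ t\leq1-1/k).
\]
For $t<1-1/k$ the map $u_k$ is $J$-holomorphic and $|\dd u_k|\leq C/(1-1/k-t)$, since otherwise rescaling would produce a sphere or a disc of area less than $\hbar$. So a subsequence converges to a $J$-holomorphic map $u:\R\times[0,1)\to M$ of area at most $\|H\|$, with $u(\R\times\{0\})\subset L$ and $u(0,0)=z$. By Hardy's inequality and Fatou's lemma it satisfies
\[
|\dd u|\leq\frac C{1-t},\qquad
\iint\frac{\dist(u,A)^2}{(1-t)^2}\,\dd s\,\dd t<\infty.
\]
Each point $(s,t)$ of $u^{-1}(B)$ has a neighbourhood of radius $c(1-t)$ which contributes a fixed positive amount to this integral. Therefore $u^{-1}(B)$ is compact. The part of $u$ in the interior of $B$ is thus a proper holomorphic curve through the centre with real boundary. By Schwarz reflection and Lelong's inequality its area is at least $\pi r^2/2$. This proves the claim.

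{\sc Step 2.} Take coordinates $x\in\R^n$ on a part of $L$, and let $D_\pm$ be the closed balls of radius $1/2$ about $(\pm1,0,\dots,0)$. For small $\rho>0$ choose a smooth $G:L\to[0,1]$ with the following properties. It takes the values $1$ and $0$ only in the interiors of $D_+$ and $D_-$, respectively. On the box $|x_1|\leq1$, $|x_i|\leq\rho$ $(i\geq2)$ it depends only on $x_1$ and increases from $0$ to $1$, with $G'>0$ for $|x_1|<1$. Fix $\epsilon\in(0,\hbar)$ so small that
\[
\{|x_1|<1,\ |\xi_1|<\epsilon G'(x_1)\}\times\prod_{i\geq2}\{|x_i|<\rho,\ |\xi_i|<\epsilon/\rho\}
\]
lies in $D^*_{R/2}L$. This set misses $L_{\epsilon G}$. After the cotangent lift of $x_1\mapsto G(x_1)$, each factor is a rectangle of area at least $2\epsilon$, symmetric about $\xi_i=0$. So the set contains balls as in Step 1 whenever $\pi r^2<2\epsilon$. We obtain $d_H(L,L_{\pm\epsilon G})=\epsilon$.

{\sc Step 3.} There is a constant $\Lambda$ with the following property. Given neighbourhoods of two distinct points $p,q\in L$, there is an isotopy $\kappa_t$ of $L$ with $\kappa_0=\mathrm{id}$ and $|\dd\kappa_t|\leq\Lambda$ such that $\kappa_1$ maps one of $D_\pm$ into the first neighbourhood and the other into the second. Indeed, a radial contraction of a ball, cut off in a fixed larger ball, has a Lipschitz constant independent of the contraction ratio. So we may first shrink $D_\pm$ towards their centres. It remains to move the centres to $p,q$ in some order. If $\dist(p,q)$ is bounded below, compactness gives a uniform bound. If $p,q$ are close, we contract a ball containing both centres by the appropriate ratio, and then use a rotation and a translation in one of finitely many coordinate balls.

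Choose $c>0$ with $G\leq1-c$ off $D_+$ and $G\geq c$ off $D_-$. Let $f$ satisfy $\min f=0$, $0<m=\max f\leq c\epsilon$ and $\Lambda|\dd f|<R/2$, and let $\eta>0$. Choose $\kappa_t$ so that $g=f\circ\kappa_1$ is at least $m-\eta$ on $D_+$ and at most $\eta$ on $D_-$. (If the order is the opposite one, use $1-G$ in place of $G$.) The cut-off cotangent lift of the isotopy preserves $L$ and carries $L_f$ to $L_g$. Since $-\eta\leq\epsilon G-g\leq\epsilon-m+\eta$, we get
\[
d_H(L,L_f)=d_H(L,L_g)\geq\epsilon-\osc(\epsilon G-g)\geq m-2\eta.
\]
Letting $\eta\to0$ finishes the proof.
\end{proof}

From now on $d$ and $d'$ are arbitrary flat metrics on $\LL$ and $\LL'$, and $\Phi$ is a surjective isometry between them. The next lemma is our substitute for smoothness of $\Phi$. Its use of diffeomorphisms supported away from a Lagrangian is familiar from \cite{Ch, Us}.

\begin{lemma}\label{L:baire}
Let $Y$ be a nonempty open subset of a Fr\'echet space, let $\Gamma:Y\to(\LL,d)$ be continuous, and let $r\geq2$. Then there are a nonempty open set $Y_0\subset Y$ and a flat chart at some $K\in\LL$ such that $\Gamma(y)=K_{F(y)}$ for $y\in Y_0$, where the admissible functions $F(y)$ are bounded in $C^r(K)$.
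\end{lemma}

\begin{proof}
For each $K\in\LL$ fix a flat chart and put $\mathcal B_K=\{K_f:\|f\|_{C^r}\leq\epsilon_K\}$. Here the norm is computed in a fixed finite atlas, and $\epsilon_K>0$ is so small that $|\dd f|\leq R/2$ for these $f$. Consider the separable metrizable space of Hamiltonians supported in a fixed compact set. If $\phi^1_{H_0}(L_0)=K$, then $\phi_H^1(L_0)\in\mathcal B_K$ for all $H$ near $H_0$. It follows that countably many sets $\mathcal B_K$ cover $\LL$. By Baire's theorem it suffices to show that they are $d$-closed.

Let $K_{f_j}\in\mathcal B_K$ converge to $A\in\LL$. We may assume that $f_j\to f$ in $C^{r-1}$. Let $Z$ be the graph of the Lipschitz form $\dd f$. If $h\in\Ham(M)$ is supported off $Z$, then it fixes $K_{f_j}$ for large $j$, so $d(hA,A)\leq2d(A,K_{f_j})\to0$. Thus all such $h$ preserve $A$, which forces $A\subset Z$. By invariance of domain $A=Z$. A smooth submanifold which is a Lipschitz graph is transverse to the fibres, so $f$ is smooth. The bound on the $C^r$-norm passes to the limit, and $A\in\mathcal B_K$.
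\end{proof}

We call $(A,B)$ a \emph{flat pair} if $A\neq B$ and $A=K_f$, $B=K_g$ in some flat chart. Let $P(A,B)$ and $Q(A,B)$ be the sets of points of $B$ over the maximum points and the minimum points of $g-f$, respectively. They are disjoint nonempty compact subsets of $A\cap B$, and $Q(A,B)=P(B,A)$.

For $H\in C_c^\infty(M)$ the Hamilton--Jacobi equation gives $\phi_H^s(B)=K_{g_s}$ with $g_s=g+sH\circ\dd g+O(s^2)$. Consequently
\begin{equation}\label{E:var}
d(A,\phi^s_HB)=d(A,B)+s\Bigl(\max_{P(A,B)}H-\min_{Q(A,B)}H\Bigr)+o(s)\qquad(s\downarrow0).
\end{equation}
So $z\in P(A,B)$ if and only if the coefficient of $s$ is positive for every $H\geq0$ with $H(z)>0$ and sufficiently small support. In particular, $P$ and $Q$ do not depend on the chart.

Let us call $A_0,\dots,A_m$ \emph{aligned} if $d(A_0,A_m)=\sum_id(A_{i-1},A_i)$. Within a flat chart this means that the successive differences of the functions have a common maximum point and a common minimum point. The following lemma transports such information between different charts. It is a metric form of the principle that geodesics have fixed extremal points \cite{BP, LM, IO}.

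\begin{lemma}\label{L:align}
Let $(A,B)$ be a flat pair.
\begin{enumerate}
\item[(a)] If $(A_1,B_1)$ is a flat pair and $A,B,A_1,B_1$ are aligned, then $P(A,B)$ meets $P(A_1,B_1)$, and $Q(A,B)$ meets $Q(A_1,B_1)$.
\item[(b)] If $A,B,D$ are aligned, then $D$ meets both $P(A,B)$ and $Q(A,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $P,Q$ and $P_1,Q_1$ for the sets of the two pairs. For $h=\phi_H^s$, invariance gives
\[
d(A,B_1)\leq d(A,hB)+d(B,A_1)+d(A_1,h^{-1}B_1),
\]
with equality at $s=0$. By \eqref{E:var},
\[
0\leq\max_PH-\min_QH-\min_{P_1}H+\max_{Q_1}H.
\]
If $P\cap P_1=\emptyset$, this fails for any $H\leq0$ which equals $-1$ on $P$ and $0$ on $Q\cup P_1$. Reversing the order of the four points gives the assertion on $Q$.

(b) If $H$ vanishes near $D$, then $d(A,D)\leq d(A,hB)+d(B,D)$, and so $\max_PH\geq\min_QH$. If $D$ missed $P$ or $Q$, a suitable $H$ would violate this.
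\end{proof}

A \emph{geodesic} is a map $\gamma$ from a nondegenerate compact interval to $\LL$ with $d(\gamma(s),\gamma(t))=c|s-t|$ for some $c>0$. A subinterval $[s,t]$, $s<t$, is \emph{flat} for $\gamma$ if its whole image lies in one flat chart. By Lemma~\ref{L:baire}, every subinterval contains a flat one. When a flat interval $[s,t]$ is shrunk, the sets $P(\gamma(s),\gamma(t))$ and $Q(\gamma(s),\gamma(t))$ can only grow.

We call $\gamma$ \emph{simple of type} $(p,q)$ if these two sets are $\{p\}$ and $\{q\}$ for every flat interval. Then $p,q\in\gamma(t)$ for all $t$, by Lemma~\ref{L:align}(b). For example, $t\mapsto L_{f+tu}$ is simple if $u$ has only one maximum point and only one minimum point. The central step of the proof is that this notion is preserved.

\begin{lemma}\label{L:simple}
If $\gamma$ is a simple geodesic, then so is $\Phi\circ\gamma$.
\end{lemma}

\begin{proof}
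Let $\gamma$ have type $(p,q)$. Let $[t_0,t_4]$ be flat for $\Phi\circ\gamma$, say $\Phi(\gamma(t))=K_{g_t}$. Suppose that $g_{t_4}-g_{t_0}$ has two distinct maximum points $a,a_1\in K$, and let $b$ be a minimum point. Every difference $g_t-g_s$, $s<t$, is then maximal at $a$ and $a_1$ and minimal at $b$. So we may shrink the interval and assume that it is flat for $\gamma$ too.

Choose $t_0<t_1<t_2<t_3<t_4$ and put $w=g_{t_2}-g_{t_1}$, $w_1=g_{t_3}-g_{t_2}$. Take smooth functions $v,v_1:K\to[0,1]$ with $v(a)=v_1(a_1)=1$, whose supports are disjoint and lie in the set where $w>w(b)$ and $w_1>w_1(b)$. For small $s,t>0$ let $B(s,t)$ be the element of $\LL'$ given by the function
\[
g_{t_2}+sv-tv_1,
\]
and put $A(s,t)=\Phi^{-1}(B(s,t))$. The function $w+sv-tv_1$ is maximal at $a$, the function $w_1-sv+tv_1$ is maximal at $a_1$, and both are minimal at $b$. For small $s<s'$ and $t<t'$ it follows that each of the sequences
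\begin{gather*}
\gamma(t_0),\ \gamma(t_1),\ A(s,t),\ A(s',t),\\
A(s,t'),\ A(s,t),\ \gamma(t_3),\ \gamma(t_4)
\end{gather*}
is aligned, because its image under $\Phi$ is.

By Lemma~\ref{L:baire} we may restrict the parameters to a square on which all $A(s,t)$ lie in one flat chart. By Lemma~\ref{L:align}(a), both pairs $(A(s,t'),A(s,t))$ and $(A(s,t),A(s',t))$ have $p$ in their set $P$ and $q$ in their set $Q$. Therefore
\[
d(A(s,t'),A(s',t))=(t'-t)+(s'-s).
\]
On the other hand,
\[
d'(B(s,t'),B(s',t))=\osc\bigl((s'-s)v+(t'-t)v_1\bigr)=\max\{s'-s,t'-t\}.
\]
This is a contradiction. Reversing time, we see that the minimum point is unique as well.

Thus $P$ and $Q$ are singletons on every flat interval of $\Phi\circ\gamma$, and they do not change when the interval is shrunk. Any two flat intervals contain disjoint subintervals. By Lemma~\ref{L:align}(a) the singletons are the same for both.
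\end{proof}

Let $p,q$ be distinct points of $L\in\LL$. Take a simple geodesic $\gamma$ of type $(p,q)$ which starts at $\gamma(0)=L$ and for which some interval $[0,\epsilon]$ is flat. Denote the type of $\Phi\circ\gamma$ by $T_L(p,q)$. It is a pair of distinct points of $\Phi(L)$.

This pair does not depend on $\gamma$. To see this, fix a simple geodesic $\eta(t)=L_{tu}$, $-1\leq t\leq0$, of type $(p,q)$. For small $\delta>0$, $\eta(-\delta)$ lies in the flat chart containing $\gamma([0,\epsilon])$. Hence $\eta(-\delta),L,\gamma(\epsilon)$ are aligned. Lemma~\ref{L:align}(a), applied to flat intervals of $\Phi\circ\eta$ in $[-\delta,0]$ and of $\Phi\circ\gamma$ in $[0,\epsilon]$, shows that these two geodesics have the same type.

We record an inequality which goes back to an argument of Figiel \cite{Fi}. Suppose that $\Phi(L_g)=K_{Fg}$, in fixed flat charts, for all $g$ in a set $Y$. Let $u$ have a unique maximum point $p$ and a unique minimum point $q$, and let $Y$ contain the segment $[f-u,f+u]$. Let $y,y'\in K$ be the base points of the two entries of $T_{L_f}(\dd f(p),\dd f(q))$, and put $\theta(g)=Fg(y)-Fg(y')$. Then $\theta$ is $1$-Lipschitz with respect to $\osc$, and $\theta(f\pm u)=\theta(f)\pm\osc u$. Hence, whenever $f+v\in Y$,
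\begin{equation}\label{E:figiel}
\osc u-\osc(u-v)\leq\theta(f+v)-\theta(f)\leq\osc(u+v)-\osc u.
\end{equation}

We now pass from pairs to points, as is done for diameter preserving maps in \cite{GM, Ca, GU}. Objects associated with $\Phi^{-1}$ are marked by a prime.

\begin{lemma}\label{L:points}
For every $L\in\LL$ there are a sign $\sigma_L$ and an injection $\psi_L:L\to\Phi(L)$ such that
\[
T_L(p,q)=
\begin{cases}
(\psi_L(p),\psi_L(q))&\text{if }\sigma_L=1,\\
(\psi_L(q),\psi_L(p))&\text{if }\sigma_L=-1.
\end{cases}
\]
They have the following properties.
\begin{enumerate}
\item[(a)] The sign $\sigma_L$ does not depend on $L$. If $L_t$ is a Hamiltonian isotopy and $p\in L_t$ for all $t$, then $\psi_{L_t}(p)$ does not depend on $t$.
\item[(b)] For each $p\in L$ there is $B\in\LL'$ which contains $\psi_L(p)$ and satisfies $\psi'_B(\psi_L(p))=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
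Work in a flat chart at $L$. Given $p\neq q$, let $u$ be a small function whose unique maximum and minimum points are $p$ and $q$, both nondegenerate. If $f,g$ are sufficiently $C^2$-small and $\dd f=\dd g$ at $p$ and $q$, then $u+g-f$ is still maximal at $p$ and minimal at $q$. So $L_{f-2u},L_{f-u},L_g,L_{g+u}$ are aligned. Applying Lemma~\ref{L:align}(a) to the images of the geodesics $L_{f+tu}$ and $L_{g+tu}$, we obtain
\begin{equation}\label{E:const}
T_{L_f}(\dd f(p),\dd f(q))=T_{L_g}(\dd g(p),\dd g(q)).
\end{equation}

Let $Z\subset L$ be finite. For distinct $p,q\in Z$ write $T_L(p,q)=(a_{pq},b_{pq})$, and take any real numbers $c_{pq}$. We claim that the measures
\[
\mu=\sum c_{pq}(\delta_p-\delta_q),\qquad
\nu=\sum c_{pq}(\delta_{a_{pq}}-\delta_{b_{pq}})
\]
have the same total variation. Choose functions $u_{pq}$ as above which are critical at all points of $Z$. Choose also a smooth $v:L\to[0,1]$ equal to $1$ at the points of $Z$ of positive $\mu$-mass and to $0$ at the other points of $Z$. By Lemma~\ref{L:baire}, the span of these functions contains an open set $Y$, as close to $0$ as we like, on which $\Phi(L_f)=K_{Ff}$ in one flat chart.

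Fix $f\in Y$ and put $B=\Phi(L_f)$. By \eqref{E:const}, $T_{L_f}=T_L$ on pairs from $Z$. The image of $L_{f+tu_{pq}}$ lies in one flat chart for small $t$, so it may be used to compute $T'_B$. Thus
\begin{equation}\label{E:inverse}
T'_B(a_{pq},b_{pq})=(p,q).
\end{equation}
Apply \eqref{E:figiel} to $\epsilon u_{pq}$ and $sv$, where $0<s\ll\epsilon\ll1$. Both outer terms equal $s(v(p)-v(q))$. Multiply by $c_{pq}$ and sum, regarding functions on $K$ as constant along the fibres. As $\nu$ has total mass zero, we get
\[
\tfrac s2\|\mu\|=s\int v\,\dd\mu=\int\bigl(F(f+sv)-Ff\bigr)\dd\nu\leq\tfrac s2\|\nu\|.
\]
The same inequality for $\Phi^{-1}$ at $B$, together with \eqref{E:inverse}, gives $\|\nu\|\leq\|\mu\|$. The claim follows.

So $T_L$ defines a linear isometry on the finitely supported measures of mass zero. Fix $q$. For distinct $p,p_1\neq q$ we have $\|\delta_p-\delta_{p_1}\|=2$, which means that $T_L(p,q)$ and $T_L(p_1,q)$ agree in exactly one coordinate. In a family of pairs with this property, the common coordinate is the same throughout. Its position defines $\sigma_L$, its value defines $\psi_L(q)$, and the other coordinate defines $\psi_L(p)$. Linearity gives the asserted formula for all pairs.

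Note that $\sigma_L$ and $\psi_L(p)$ are determined by the values of $T_L$ on the pairs from any three-point set containing $p$. Assertion (b) is then \eqref{E:inverse} for such a set.

For (a), choose a function $\chi$ equal to $1$ near three points of $L$, one of which is $p$, and to $0$ near three others. Apply \eqref{E:const} first to $0,\chi f$ and then to $\chi f,f$. For $C^2$-small $f$ we find that $\sigma_{L_f}=\sigma_L$, and that $\psi_{L_f}(p)=\psi_L(p)$ if $\dd f(p)=0$. Hence both quantities are locally constant along the isotopies in question.
\end{proof}

We have now everything needed for the main result.

\begin{proof}[Proof of Theorem~\ref{T:main}]
We first show that the maps $\psi_L$ fit together. This requires an argument, because the Lagrangians through a given point need not form a connected family. Next we prove continuity along Lagrangians. Finally we obtain differentiability from \eqref{E:figiel} by interpolation, and construct a generating function.

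{\sc Step 1.} Suppose that $p\in A\cap A_1$ and that $a=\psi_A(p)$ differs from $a_1=\psi_{A_1}(p)$. By Lemma~\ref{L:points}(b) there are $B,B_1\in\LL'$ with $\psi'_B(a)=\psi'_{B_1}(a_1)=p$. Choose a Hamiltonian isotopy $h_t$ with $h_0=\mathrm{id}$ and $h_1B=B_1$. After composing it with an isotopy which preserves $B$, we may assume that $x=h_1^{-1}(a_1)$ differs from $a$.

We may also assume that the curve $h_t(x)$ avoids $a$. Indeed, take a ball $W$ about $a$ whose closure contains neither $x$ nor $a_1$, and a point $a_*\in W$ off the curve. Let $m_s$ be a Hamiltonian isotopy supported in $W$ with $m_0=\mathrm{id}$ and $m_1(a_*)=a$. Replace $h_t$ by $m_{\beta(t)}h_t$, where $\beta(0)=\beta(1)=0$ and $\beta(t)=1$ whenever $h_t(x)\in W$.

Cutting off the Hamiltonian near $a$, we obtain an isotopy $k_t$ which fixes $a$ and satisfies $k_t(x)=h_t(x)$. The isotopy $k_tB$ joins $B$ to $k_1B$ through Lagrangians containing $a$. The isotopy $h_1h_t^{-1}k_tB$ joins $B_1$ to $k_1B$ through Lagrangians containing $a_1$. By Lemma~\ref{L:points}(a), the injection $\psi'_{k_1B}$ sends both $a$ and $a_1$ to $p$, which is absurd.

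Every point of $M$ lies on a member of $\LL$. So the maps $\psi_L$ are restrictions of one map $\psi:M\to M'$, and likewise we obtain $\psi':M'\to M$. By Lemma~\ref{L:points}(b) these maps are mutually inverse. From $\psi(L)\subset\Phi(L)$ and $\psi'(\Phi(L))\subset L$ we get $\psi(L)=\Phi(L)$. The bijection is unique, since each point is the intersection of the members of $\LL$ containing it.

{\sc Step 2.} Let $z_j\to z$ in $L\in\LL$. As $\psi(L)$ is compact, any limit point of $(\psi(z_j))$ has the form $\psi(z_*)$ with $z_*\in L$. If $z_*\neq z$, choose $h\in\Ham(M)$ supported near $z_*$ with $z_*\notin hL$. The compact set $\psi(hL)$ contains $\psi(z_j)$ for large $j$ but does not contain $\psi(z_*)$, a contradiction. So $\psi|_L$ is a homeomorphism onto $\Phi(L)$. In particular, $\dim M'=2n$.

{\sc Step 3.} Let $\sigma$ be the sign from Lemma~\ref{L:points}. Changing the sign of $\omega'$ interchanges $P$ and $Q$ in $\LL'$, so we may assume that $\sigma=1$. We may also assume that $k\geq2$. Put $m=k+n+1$ and $r=2m+1$.

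Let $O\subset M$ be a nonempty open set. Apply Lemma~\ref{L:baire} to $f\mapsto\Phi(L_f)$ near a Lagrangian which meets $O$, and recentre the chart by a fibrewise translation. We obtain $L\in\LL$ meeting $O$ and a convex symmetric open neighbourhood $U$ of $0$ in $C^\infty(L)$ such that
\begin{equation}\label{E:tame}
\Phi(L_f)=K_{Ff},\qquad\|Ff\|_{C^r}\leq C\qquad(f\in2U).
\end{equation}
Normalize the functions $Ff$ to vanish at a fixed point $y_0\in K$. Define homeomorphisms $\pi_f:K\to L$ by
\[
\psi\bigl(\dd f(\pi_f(y))\bigr)=\dd(Ff)(y).
\]

Choose $c_0>0$ so that for any two points of $L$ there is a third one at distance at least $c_0$ from both. For $\dist(p,q)\geq c_0$, a difference of two bumps gives a function $u\in U$ with
\[
u(p)-u\geq c\dist(\cdot,p)^2,\qquad u-u(q)\geq c\dist(\cdot,q)^2,
\]
where $c$ does not depend on $p,q$. Then
\[
\osc(u\pm v)\leq\osc u\pm(v(p)-v(q))+\|\dd v\|_\infty^2/(2c).
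\]
Insert this in \eqref{E:figiel}, and compare nearby points by way of a distant third one. The result is
\begin{equation}\label{E:taylor}
\osc\bigl(F(f+v)-Ff-v\circ\pi_f\bigr)\leq\|\dd v\|_\infty^2/c\qquad(f,v\in U).
\end{equation}

Fix $v\in U$ and put $w_j=2^j\bigl(F(f+2^{-j}v)-Ff\bigr)$. By \eqref{E:taylor}, $w_j$ is uniformly within $C2^{-j}$ of $v\circ\pi_f-v(\pi_f(y_0))$. By \eqref{E:tame}, $\|w_j\|_{C^r}\leq C2^j$. The interpolation inequality $\|w\|_{C^m}\leq C\|w\|_\infty^{1-m/r}\|w\|_{C^r}^{m/r}$ gives
\[
\|w_{j+1}-w_j\|_{C^m}\leq C2^{-j/r}.
\]
So $w_j$ converges in $C^m$, uniformly in $f\in U$. By the same inequality each $w_j\in C^m(K)$ depends continuously on $f$. The additive constant $v(\pi_f(y_0))$ is determined by the limit, since $\max(v\circ\pi_f)=\max v$. Let $v$ run through small multiples of the components of an embedding of $L$ in a Euclidean space. We conclude that $\pi_f$ is of class $C^m$ and depends continuously on $f$ in the $C^m$-topology.

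{\sc Step 4.} By Sard's theorem $\pi_0$ has a regular value $p\in L\cap O$. For $f$ near $0$ the maps $\pi_f^{-1}$ are bounded in $C^m$ on a fixed neighbourhood of $p$. Hence so are the maps
\[
x\mapsto\psi(\dd f(x))=\dd(Ff)(\pi_f^{-1}(x)).
\]
Take cotangent coordinates $(x,\xi)$ centred at $p$, and a cut-off function $\chi$ with small support which equals $1$ near $p$. Use the functions $f=\chi(x)\,a\cdot x$ and $f=\chi(x)(a\cdot x+\epsilon|x|^2/2)$, with a fixed small $\epsilon>0$ and variable small $a\in\R^n$. We see that, near $p$, the map $\psi$ is uniformly $C^m$ along the planes $\xi=a$ and along the planes $\xi-\epsilon x=a$.

We are in the elementary case of Journ\'e's lemma \cite{Jo}. In the linear coordinates $(\xi,\xi-\epsilon x)$, all pure partial derivatives of $\psi$ up to order $m$ are bounded. So $\psi$ is Lipschitz near $p$, and by the Fourier transform it belongs locally to the Sobolev space $H^m$. As $m>k+n$, it is $C^k$ near $p$.

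Write $\psi(x,\xi)=(y,\eta)$ in cotangent coordinates over $K$, and put $f_\xi=\chi(x)\,\xi\cdot x$. Pick $q\in L$ outside the support of $\chi$. The base point $y_1$ of $\psi(q)$ satisfies $\pi_{f_\xi}(y_1)=q$ for all small $\xi$. Put
\[
S(y,\xi)=Ff_\xi(y)-Ff_\xi(y_1).
\]
Then $\partial_yS=\eta$, and \eqref{E:taylor} gives $\partial_\xi S=\pi_{f_\xi}(y)=x$. Both derivatives are continuous in $(y,\xi)$. So the $C^1$ form $\eta\,\dd y+x\,\dd\xi$ in the variables $(x,\xi)$ is exact. Therefore $\dd\eta\wedge\dd y=\dd\xi\wedge\dd x$, that is, $\psi^*\omega'=\omega$ near $p$.

Let $\Omega$ be the open set of points near which $\psi$ is $C^k$ and symplectic. As $O$ was arbitrary, $\Omega$ is dense. On $\Omega$ the map $\psi$ is an injective local diffeomorphism. The open set $\psi(\Omega)$ meets the corresponding dense open set $\Omega'$ for $\psi^{-1}$, so the signs of $\psi$ and $\psi^{-1}$ agree. It follows that $\psi(\Omega)=\Omega'$, and the proof is complete.
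\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:regular}]
(i) Around any point of $M$ there are Darboux coordinates in which some member of $\LL$ is a line through the origin. Cut-off rotations and translations show that every segment near the origin lies on a member of $\LL$. The same holds in $M'$.

Let $z\in M$, and let $\Sigma$ be the boundary of a small coordinate square centred at $\psi(z)$. Its sides lie on members of $\LL'$, so $\psi^{-1}(\Sigma)$ is compact, and it does not contain $z$. If $z_1$ is close to $z$, then the segment $[z,z_1]$ misses $\psi^{-1}(\Sigma)$. Its image is connected, so $\psi(z_1)$ lies inside the square. Thus $\psi$ is continuous, and by symmetry so is $\psi^{-1}$.

(ii) A symplectic or antisymplectic diffeomorphism carries charts to charts, up to the map $\xi\mapsto-\xi$. This gives one implication. Conversely, let $\Phi$ be a homeomorphism for the smooth topologies. Then \eqref{E:tame} holds at every $L$, for every $r$, with $K=\Phi(L)$ and a suitable $U$. By Step 3 above, $\pi_0=\psi^{-1}|_K$ is smooth. By symmetry its inverse is smooth too, so every $p\in L$ is a regular value. Step 4 now applies at every point of $M$ and for every $k$.
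\end{proof}

For the last theorem we need infinitely many disjoint open sets of which no Lagrangian meets more than finitely many. In dimension at least four these sets can be chosen connected and long.

\begin{lemma}\label{L:tubes}
Let $n\geq2$. There are pairwise disjoint connected open sets $O_k\subset\R^{2n}$ and a compact set $\Gamma$, disjoint from all of them, with the following properties. The diameters of the $O_k$ are bounded away from zero, $\sup_{z\in O_k}\dist(z,\Gamma)\to0$, and every smooth submanifold of codimension at least two which is closed in a neighbourhood of $\Gamma$ meets only finitely many $O_k$.
\end{lemma}

\begin{proof}
We build a copy of the von Koch curve whose plane turns slowly as the scale decreases. Put $m(\epsilon)=(1,\epsilon,\dots,\epsilon^{2n-1})$ and define $\Pi(\epsilon):\R^2\to\R^{2n}$ by
\[
\Pi(\epsilon)w=w_1m(\epsilon)+w_2m'(\epsilon)\qquad(0\leq\epsilon\leq1).
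\]
The first two coordinates show that $|\Pi(\epsilon)w|\geq|w|/2$. Let $E$ be a linear subspace of codimension at least two. Two independent linear forms vanishing on $E$, composed with $m$, give two independent polynomials. Their Wronskian is a nonzero polynomial of degree less than $4n$. Hence, for small $\epsilon$,
\begin{equation}\label{E:wronski}
\dist(\Pi(\epsilon)w,E)\geq c_E\,\epsilon^{4n}|w|.
\end{equation}

Let $W:[0,1]\to\R^2$ be the standard parametrization of the von Koch curve of diameter $1$, so that $|W(s)-W(t)|$ is comparable with $|s-t|^{\log3/\log4}$. Taking differences of successive polygonal approximations, write $W=\sum_{i\geq0}V_i$, where $|V_i|\leq C3^{-i}$ and $V_i$ is $C(4/3)^i$-Lipschitz. Put
\[
\ell_i=\ell_0+i,\qquad\Pi_i=\Pi(1/\log\ell_i),\qquad
\Theta=\sum_i\Pi_iV_i,\qquad\Gamma=\Theta([0,1]).
\]
The number $\ell_0$ will be large, and the constants $C$ do not depend on it. We have $\|\Pi_i-\Pi_j\|\leq C|i-j|/\ell_j$. If $|W(s)-W(t)|\leq5\cdot3^{-j}$, then $|s-t|\leq C4^{-j}$ and so $|V_i(s)-V_i(t)|\leq C3^{-j}(3/4)^{|i-j|}$. Summing over $i$, we get in this case
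\begin{equation}\label{E:chord}
\bigl|\Theta(s)-\Theta(t)-\Pi_j(W(s)-W(t))\bigr|\leq C3^{-j}/\ell_j.
\end{equation}

Let $\Sigma_k$ be the boundary of the unbounded component of the complement of the closed $3^{-k}$-neighbourhood of the von Koch curve. It is a connected set of diameter at least $1$, and its points have distance exactly $3^{-k}$ from the curve. Let $O_k$ be the union of the open balls of radius $3^{-k}/\sqrt{\ell_k}$ about the points
\[
z(w,s)=\Theta(s)+\Pi_k(w-W(s))\qquad(w\in\Sigma_k,\ |w-W(s)|<2\cdot3^{-k}).
\]
For large $\ell_0$, the balls belonging to the same $w$ meet each other by \eqref{E:chord}. The component of $O_k$ containing them is locally constant in $w$, so $O_k$ is connected.

Let $z$ lie in the ball about $z(w,s)$, and let $t\in[0,1]$. Choose $j\in\{0,\dots,k\}$ with $3^{-j}\leq|w-W(t)|<3^{1-j}$. From \eqref{E:chord} and the bound on $\Pi_k-\Pi_j$ we obtain
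\begin{equation}\label{E:tube}
\bigl|z-\Theta(t)-\Pi_j(w-W(t))\bigr|\leq C3^{-j}/\sqrt{\ell_j}.
\end{equation}
For large $\ell_0$ this gives $|z-\Theta(t)|\geq3^{-j}/4$. Therefore
\[
3^{-k}/4\leq\dist(z,\Gamma)\leq C3^{-k}\qquad(z\in O_k),
\]
and a sufficiently sparse subsequence of the $O_k$ is pairwise disjoint. For $k\geq1$ take two centres $z(w,s)$ and $z(w',t)$ with $|w-w'|\geq1$. Then $j\leq1$, and we see that the diameter of $O_k$ is at least $1/12-C3^{-k}$.

Finally, suppose that a submanifold $N$ as in the statement contains points $z_k\in O_k$ for infinitely many $k$. Let $w_k,s_k$ be the corresponding parameters. We may assume that $s_k\to t$. Then $z_k\to\Theta(t)\in N$, and the integers $j=j(k)$ in \eqref{E:tube} tend to infinity. Let $E$ be the tangent space of $N$ at $\Theta(t)$. Since $|z_k-\Theta(t)|\leq C3^{-j}$, the distance of $z_k-\Theta(t)$ from $E$ is $O(9^{-j})$. Now \eqref{E:wronski} and \eqref{E:tube} yield
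\[
(\log\ell_j)^{-4n}=O(\ell_j^{-1/2}),
\]
which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exotic}]
Let $O_k\subset M$ be pairwise disjoint open sets such that each member of $\LL$ meets only finitely many of them. Let $h_k\in\Ham(M)$ be supported in $O_k$. Define a bijection $\psi$ of $M$ to be $h_k$ on $O_k$ and the identity elsewhere. On the union of any two members of $\LL$, the map $\psi$ agrees with a finite product of the $h_k$. The analogous statement holds for $\psi^{-1}$. So $\psi$ induces a surjective isometry of every invariant metric on $\LL$.

(i) In Darboux coordinates let $O_k$, for large $k$, be the ball of radius $2^{-4k}$ about the point with $x_1=2^{-2k}$, $\xi_1=2^{-3k}$ and all other coordinates zero. Suppose that a Lagrangian $L$ meets infinitely many of these balls. Then $0\in L$ and $\partial/\partial x_1\in T_0L$. As $T_0L$ is Lagrangian, $\xi_1$ vanishes on it, and so $\xi_1(z)=O(|z|^2)$ on $L$. But on $O_k$ the coordinate $\xi_1$ is of order $2^{-3k}$, while $|z|^2$ is of order $2^{-4k}$. This is a contradiction.

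Choose $h_k$ whose derivative at the centre of $O_k$ has norm at least $k$. As the balls shrink to $0$, the map $\psi$ is a homeomorphism. It is not Lipschitz on any neighbourhood of $0$.

(ii) Place a rescaled copy of the sets of Lemma~\ref{L:tubes} in a Darboux ball. Lagrangians have codimension $n\geq2$, so each of them meets only finitely many $O_k$. Since $O_k$ is connected, we can choose $h_k$ and $z_k\in O_k$ with $|h_k(z_k)-z_k|\geq c$. A subsequence of $(z_k)$ converges to a point $z\in\Gamma$, and $\psi(z)=z$. Hence $\psi$ is discontinuous at $z$.
\end{proof}

\section{An Open Problem}

Theorem~\ref{T:main} identifies the isometry group of $(\LL,d_H)$ with a group of bijections of $M$ which map $\LL$ onto itself. By Theorem~\ref{T:regular}, its smooth elements are exactly the symplectic and antisymplectic diffeomorphisms preserving $\LL$, and by Theorem~\ref{T:exotic} there are always other elements. For a non-smooth bijection we have found necessary conditions, and we have not shown that they are sufficient.

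\smallskip
{\it Problem.} Let $\psi$ be a bijection of $M$ which maps $\LL$ onto itself and is a symplectic $C^1$-diffeomorphism between dense open sets. Does $\psi$ preserve Hofer's metric on $\LL$?
\smallskip

A positive answer would turn Theorem~\ref{T:main} into a description of the isometry group in which the metric no longer appears.

\end{document}
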